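\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathsf G}
\newcommand{\OO}{\mathsf O}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\TT}{\mathcal T}
\newcommand{\UU}{\mathcal U}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{\sc Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{mainthm*}{\sc Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Nonplanar minimal spheres in elongated ellipsoids]{Nonplanar minimal spheres\\ in arbitrary elongated ellipsoids}
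\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $3$-dimensional ellipsoid whose longest semiaxis is at least $m$ times the second longest contains at least $m-1$ pairwise noncongruent nonplanar embedded minimal $2$-spheres. This removes the assumption of rotational symmetry from a theorem of Bettiol and Piccione. For ellipsoids of revolution, we double their lower bound on the growth rate of the number of such spheres. We also describe the limits of our examples as the longest semiaxis tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

Given $a,b,c,d>0$, let
\begin{equation*}
E(a,b,c,d):=\left\{x\in\R^4:\frac{x_1^2}{a^2}+\frac{x_2^2}{b^2}+\frac{x_3^2}{c^2}+\frac{x_4^2}{d^2}=1\right\},
\end{equation*}
and let $\tau_i$ be the reflection of $\R^4$ that changes the sign of $x_i$. The four $2$-spheres $\Sigma_i:=E(a,b,c,d)\cap\{x_i=0\}$ are totally geodesic. We call a surface \emph{planar} if it lies in a hyperplane of $\R^4$. Yau \cite[p.~127]{Yau87} asked whether an ellipsoid can contain a minimal $2$-sphere that is not planar.

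A round sphere cannot, by Almgren \cite{Alm66}. Haslhofer and Ketover \cite{HK19} gave the first examples: for fixed $b,c,d$ and large $a$, there is at least one nonplanar embedded minimal $2$-sphere. Bettiol and Piccione \cite{BP} proved that the number of noncongruent examples tends to infinity with $a$, provided that two of the semiaxes $b,c,d$ coincide. Petrides \cite{Pet23} obtained examples with $b=c=d$ by optimizing combinations of Laplace eigenvalues. Without rotational symmetry, the best result we know is due to Talipov \cite[Theorem~1.4]{Tal26}, who combined the four minimal spheres of Wang and Zhou \cite{WZ23} with area estimates to find \emph{three} nonplanar ones for large $a$.

We show that no rotational symmetry is needed to have arbitrarily many, and that the required elongation is explicit. Let $N(a,b,c,d)$ be the number of nonplanar embedded minimal $2$-spheres in $E(a,b,c,d)$, counted up to isometries of the ellipsoid.

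\begin{mainthm*}
For all $a,b,c,d>0$,
\begin{equation*}
N(a,b,c,d)\geq\left\lfloor\frac{a}{\max\{b,c,d\}}\right\rfloor-1.
\end{equation*}
\end{mainthm*}

\subsection{Statement of main results}
After permuting the last three coordinates, the above is contained in case (I) of our first main result. We write $|S|$ for the area of a surface $S$.

\begin{mainthm}\label{thmA}
Suppose that
\begin{equation*}
\text{\rm (I)}\quad d\geq\max\{b,c\},\qquad\text{or}\qquad\text{\rm (II)}\quad b=c.
\end{equation*}
For each integer $m$ with $2\leq m\leq a/d$, there is a nonplanar embedded minimal $2$-sphere $S_m\subset E(a,b,c,d)$ whose intersection with $\Sigma_4$ is transverse and consists of exactly $m$ circles. It is invariant under $\tau_2$, $\tau_3$ and $\tau_1\tau_4^m$, and in case {\rm (I)} it satisfies $|S_m|\leq 4\pi m d^2$. The spheres $S_m$ are pairwise noncongruent, so
\begin{equation*}
N(a,b,c,d)\geq\lfloor a/d\rfloor-1.
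\end{equation*}
\end{mainthm}

In case (II), this yields $\liminf_{a\to\infty}N(a,b,b,d)/a\geq 1/d$, while the lower bound in \cite[Theorem~A]{BP} is $1/(2d)$. The examples of \cite{BP} bifurcate from $\Sigma_4$ at certain values $a=a_m$, and it is conjectured there that $a_m=m$ if $b=c=d=1$. The estimate behind Theorem~\ref{thmA} gives $a_m<md$ for every $m\geq2$, so this conjecture is false; see Corollary~\ref{cor:instants}.

Our second main result places no condition on $b,c,d$. It extends the convergence and the index bound that Bettiol and Piccione obtained for $b=c$, see \cite[Theorem~B]{BP} and its proof. Note that $\Sigma_1$ does not depend on $a$.

\begin{mainthm}\label{thmB}
Let $b,c,d>0$ and $m\geq2$. For all sufficiently large $a$, there is a nonplanar embedded minimal $2$-sphere $S_m(a)\subset E(a,b,c,d)$, of Morse index at least $m-1$, that meets $\Sigma_4$ transversely in exactly $m$ circles. As $a\to\infty$, we have $|S_m(a)|\to m|\Sigma_1|$, and $S_m(a)$ converges to $\Sigma_1$ with multiplicity $m$, smoothly away from $(0,0,0,\pm d)$.

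If $b,c,d$ are distinct, then the three spheres obtained by letting each of $x_2,x_3,x_4$ play the role of $x_4$ are pairwise noncongruent for large $a$.
\end{mainthm}

Unlike in Theorem~\ref{thmA}, we have no explicit threshold for $a$ in Theorem~\ref{thmB}.

\subsection{Overview of proofs}
As in \cite{BP}, we follow solutions that bifurcate from $\Sigma_4$, and we tell them apart by counting their circles of intersection with $\Sigma_4$. This use of nodal counts goes back to Rabinowitz \cite{Rab71}. In \cite{BP}, rotational symmetry reduces the problem to an ODE, whose uniqueness theorem prevents tangencies with $\Sigma_4$ and so keeps the count constant. The main difficulty in general is to exclude tangencies for solutions of a PDE.

We use the fact, emphasized by Petrides \cite{Pet23}, that the coordinates $x_1,\dots,x_4$ on a minimal surface in $E(a,b,c,d)$ are eigenfunctions of one conformal metric, with eigenvalues $a^{-2},b^{-2},c^{-2},d^{-2}$. On an embedded sphere on which $\tau_2$ and $\tau_3$ act as reflections, $x_2$ and $x_3$ are first Dirichlet eigenfunctions of half-spheres. If $d\geq\max\{b,c\}$, then no nodal domain of $x_4$ fits inside these halves, so each nodal domain winds around the sphere. (For an earlier use of nodal domains and reflections on minimal surfaces, see Choe and Soret \cite{CS09}.) From this we deduce in Section~\ref{sec:sturm} that the invariant eigenfunctions with eigenvalue at most $d^{-2}$ obey the Sturm oscillation theorem. In particular, there are no tangencies.

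Degree theory for minimal spheres was developed by White \cite{Whi91}. Here the reflections eliminate the M\"obius group, and we can simply apply the Leray--Schauder degree to equivariant harmonic maps; see Sections~\ref{sec:setup} and \ref{sec:jacobi}. We vary the semiaxis $d$, which leaves $\Sigma_4$ unchanged. Solutions with $m\geq2$ nodal circles do not exist at $d=a$, and their degree jumps once as $d$ decreases. A comparison with trigonometric polynomials shows that the jump occurs at a value larger than $a/m$. This proves Theorem~\ref{thmA} in Section~\ref{sec:main}. In Section~\ref{sec:asymptotic}, we show that for large $a$ the area also separates the solutions. This lets us carry the degree into the range $d<\max\{b,c\}$ and prove Theorem~\ref{thmB}.

\section{Preliminaries}

Throughout, $S^2\subset\R^3$ is the round unit sphere, $\Delta=\operatorname{div}\nabla$, and conformal maps may reverse orientation. Eigenvalues are listed with multiplicity, starting from the index $0$.

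\subsection{Compactness and eigenvalue bounds}
We use White's version \cite[Theorem~2.1]{Whi18} of the compactness theorem of Choi and Schoen \cite{CS85}.

\begin{theorem}[White]\label{thm:white}
Let $g_n\to g$ be smoothly converging metrics on a $3$-manifold, and let $M_n$ be properly embedded $g_n$-minimal surfaces whose area and genus are uniformly bounded on compact sets. Then a subsequence converges to a smooth properly embedded $g$-minimal surface $M$, smoothly and with finite multiplicity away from a discrete set. Along a component of $M$ of multiplicity one, the convergence is smooth everywhere. A two-sided component of higher multiplicity is stable.
\end{theorem}

By the monotonicity formula, the convergence also holds as varifolds and locally in the Hausdorff distance. The next result is proved in \cite{KNPP21}; the case $k=1$ is due to Hersch.

\begin{theorem}[Karpukhin--Nadirashvili--Penskoi--Polterovich]\label{thm:knpp}
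For any smooth metric on $S^2$, the product of the area and the $k$-th Laplace eigenvalue is at most $8\pi k$.
\end{theorem}

By Choi and Wang \cite{CW83}, an embedded minimal $2$-sphere in a $3$-sphere with $\Ric\geq\kappa>0$ has first positive eigenvalue at least $\kappa/2$. Hence its area is at most $16\pi/\kappa$.

We also need the continuity of uniformization \cite{AB60,EE69}. Let $g_n\to g$ be smoothly converging metrics on a $2$-sphere $S$, and let $h_n\colon S^2\to(S,g_n)$ be conformal diffeomorphisms that induce the same orientation and agree at three given points. Then $h_n$ converges smoothly to a conformal diffeomorphism $S^2\to(S,g)$.

Finally, the second fundamental form of $E(a,b,c,d)$ has rank $3$. By the Beez--Killing rigidity theorem \cite[Ch.~VII, \S6]{KN69}, every isometry of $E(a,b,c,d)$ is therefore the restriction of an orthogonal map, which commutes with $\diag(a^{-2},b^{-2},c^{-2},d^{-2})$.

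\subsection{Fixed point index}\label{sub:index}
Let $\UU$ be an open subset of a Banach space $X$, and let $K\colon(0,\infty)\times\UU\to X$ be a locally compact $C^1$ map. Set $\ZZ:=\{(t,u):K(t,u)=u\}$. For $\mathcal C\subset\ZZ$ and an interval $J$, write
\begin{equation*}
\mathcal C_J:=\mathcal C\cap(J\times\UU),\qquad \mathcal C(t):=\{u:(t,u)\in\mathcal C\}.
\end{equation*}
If $C$ is a compact, relatively open subset of $\ZZ(t)$, let $i(t,C)$ be the Leray--Schauder degree of $\Id-K(t,\cdot)$ on a small neighborhood of $C$. It has the following standard properties, see e.g.\ \cite{GD03}.
\begin{enumerate}[(D1)]
\item It is additive over disjoint unions, and $i(t,\emptyset)=0$.
\item If $J$ is a compact interval and $\mathcal C$ is compact and relatively open in $\ZZ_J$, then $i(t,\mathcal C(t))$ is independent of $t\in J$.
\item If $u\in\ZZ(t)$ and $1$ is not an eigenvalue of $\partial_uK(t,u)$, then $u$ is isolated in $\ZZ(t)$ and $i(t,\{u\})=(-1)^\nu$. Here $\nu$ is the total algebraic multiplicity of the eigenvalues of $\partial_uK(t,u)$ in $(1,\infty)$.
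\end{enumerate}

\section{Minimal $2$-spheres with reflection symmetries}\label{sec:setup}

Fix $a,b,c>0$ and an integer $m\geq2$. The last semiaxis is now a parameter $t>0$, and we set
\begin{equation*}
E_t:=E(a,b,c,t),\qquad D_t:=\diag(a^{-2},b^{-2},c^{-2},t^{-2}).
\end{equation*}
Let $y_1,y_2,y_3$ be the coordinates on $S^2\subset\R^3$, let $e_1,e_2,e_3$ be the standard basis, and let $\sigma_i$ be the reflection that changes the sign of $y_i$. The group $\OO(2)$ acts on $S^2$ in the variables $(y_2,y_3)$, and on $\R^4$ in the variables $(x_2,x_3)$. Its diagonal subgroup $\G_0$ is generated by $\sigma_2,\sigma_3$ on $S^2$, and by $\tau_2,\tau_3$ on $\R^4$. We fix a group $\G$, which is either $\G_0$ or $\OO(2)$, the latter being allowed only if $b=c$.

\subsection{Reduction to a fixed point problem}
Let $X$ be the Banach space of $C^{1,1/2}$ maps $u=(u_1,\dots,u_4)\colon S^2\to\R^4$ such that
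\begin{equation}\label{eq:equiv}
u\circ g=g\circ u\quad\text{for all }g\in\G,\qquad u\circ\sigma_1=\tau_1\tau_4^m\circ u.
\end{equation}
Let $\UU\subset X$ be the open subset of embeddings that do not take the value $0$. For $u\in\UU$, define
\begin{equation*}
q:=\langle D_tu,u\rangle-1,\qquad
\rho=\rho(t,u):=\frac{\langle D_t\,\dd u,\dd u\rangle-q}{|D_tu|^2},
\end{equation*}
where $\langle D_t\,\dd u,\dd u\rangle=\sum_i(D_t)_{ii}|\nabla u_i|^2$. The function $\rho$ is invariant under $\G$ and $\sigma_1$. We study the equation
\begin{equation}\label{eq:main}
\Delta u+\rho\,D_tu=0.
\end{equation}
Its solutions in $\UU$ are the fixed points of
\begin{equation*}
K(t,u):=(1-\Delta)^{-1}\big(u+\rho(t,u)D_tu\big).
\end{equation*}
By Schauder theory, $K$ is a smooth map from $(0,\infty)\times\UU$ into $X\cap C^{2,1/2}$, so it is locally compact as a map into $X$. We use the notation of Section~\ref{sub:index} for this $K$.

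\begin{lemma}\label{lem:fixed}
A map $u\in\UU$ belongs to $\ZZ(t)$ if and only if it is a smooth conformal parametrization of a minimal $2$-sphere in $E_t$. In this case, $\rho>0$.
\end{lemma}

\begin{proof}
For any $u\in\UU$ of class $C^2$, the definition of $\rho$ gives
\begin{equation}\label{eq:constraint}
\langle D_tu,\Delta u+\rho D_tu\rangle=\tfrac12\Delta q-q.
\end{equation}
A solution of \eqref{eq:main} is smooth by elliptic regularity and satisfies $\Delta q=2q$. Thus $q\equiv0$, that is, $u$ maps into $E_t$. For maps into $E_t$, the vector $D_tu$ is normal to $E_t$, and \eqref{eq:constraint} shows that $\Delta u+\rho D_tu$ is the tangential part of $\Delta u$. So \eqref{eq:main} is the harmonic map equation. A harmonic map from $S^2$ is weakly conformal, since its Hopf differential vanishes, and a conformal immersion is harmonic exactly when it is minimal. Finally, $\rho>0$ because $q=0$ and $\dd u\neq0$.
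\end{proof}

For $(t,u)\in\ZZ$, we denote by
\begin{equation*}
0=\lambda_0(t,u)<\lambda_1(t,u)\leq\lambda_2(t,u)\leq\cdots
\end{equation*}
the eigenvalues of the problem
\begin{equation}\label{eq:eigen}
-\Delta f=\lambda\,\rho(t,u)\,f
\end{equation}
on \emph{$\G$-invariant} functions. By the min-max principle, they are continuous on $\ZZ$. According to \eqref{eq:equiv} and \eqref{eq:main}, the components $u_1$ and $u_4$ are $\G$-invariant solutions of \eqref{eq:eigen} with $\lambda=a^{-2}$ and $\lambda=t^{-2}$, respectively.

\subsection{Compactness}
Conformal reparametrizations cause no loss of compactness, because of the symmetries \eqref{eq:equiv}.

\begin{proposition}\label{prop:compact}
The set $\ZZ_J$ is compact for every compact interval $J\subset(0,\infty)$.
\end{proposition}

\begin{proof}
Let $(t_n,u^n)\in\ZZ_J$ with $t_n\to t$, and let $S_n:=u^n(S^2)$. The ellipsoids $E_{t_n}$ converge smoothly to $E_t$ and have a uniform positive lower bound on Ricci curvature, so the areas $|S_n|$ are bounded. Closed embedded minimal surfaces in $E_t$ are two-sided and unstable. By Theorem~\ref{thm:white}, a subsequence of $S_n$ converges smoothly, with multiplicity one, to an embedded minimal sphere $S\subset E_t$. This sphere is invariant under $\G$ and $\tau_1\tau_4^m$.

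For large $n$, the nearest point projection onto $S$ restricts to an equivariant diffeomorphism $S_n\to S$. Its inverse $\psi_n$ converges smoothly to the inclusion of $S$. The maps $h_n:=\psi_n^{-1}\circ u^n\colon S^2\to S$ are equivariant diffeomorphisms, and they are conformal for the metrics induced on $S$ by $\psi_n$.

The pair $\{\pm e_i\}$ is the fixed point set of the group generated by the two reflections $\sigma_j$ with $j\neq i$. Hence $h_n(\{\pm e_i\})$ is the fixed point set in $S$ of the corresponding group, which does not depend on $n$. Along a subsequence, the points $h_n(e_1),h_n(e_2),h_n(e_3)$ and the orientation induced by $h_n$ are therefore constant. By continuity of uniformization, $u^n=\psi_n\circ h_n$ converges smoothly to a conformal parametrization of $S$. It satisfies \eqref{eq:equiv}, so it lies in $\ZZ(t)$.
\end{proof}

\section{Jacobi equation of the planar solution}\label{sec:jacobi}

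The sphere $\Sigma_4\subset E_t$ does not depend on $t$. The elements of $\ZZ(t)$ with $u_4\equiv0$ are the conformal diffeomorphisms $S^2\to\Sigma_4$ that satisfy \eqref{eq:equiv}. We call them \emph{trivial solutions}, and we denote the set they form by $\TT$.

\begin{lemma}\label{lem:trivial}
The set $\TT$ is nonempty and finite. If $v,v'\in\TT$, then $v'=v\circ\sigma$, where $\sigma$ is an isometry of $S^2$ that commutes with $\G$ and $\sigma_1$.
\end{lemma}

\begin{proof}
If $\G=\G_0$, map the closed positive octant of $S^2$ conformally onto that of $\Sigma_4$, sending $e_i$ to the vertex on the $x_i$-axis. By Schwarz reflection and removal of the singularities at the vertices, this map extends to an element of $\TT$. If $\G=\OO(2)$, the usual isothermal coordinates on the surface of revolution $\Sigma_4$, centered at its equator, give an element of $\TT$.

Given $v,v'\in\TT$, the conformal map $\sigma:=v^{-1}\circ v'$ commutes with $\G$ and $\sigma_1$, so it preserves each pair $\{\pm e_i\}$. A conformal map that fixes all six points $\pm e_i$ is the identity. Hence $\sigma$ lies in the finite group generated by $\sigma_1,\sigma_2,\sigma_3$.
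\end{proof}

For $v\in\TT$, the weight $\rho(t,v)$ does not depend on $t$. By Lemma~\ref{lem:trivial}, the numbers
\begin{equation*}
\Lambda_j:=\lambda_j(t,v),\qquad v\in\TT,
\end{equation*}
depend neither on $t$ nor on $v$. By conformal invariance, they are the $\G$-invariant eigenvalues of $-\Delta_{\Sigma_4}f=\lambda\rho_0f$, where $\rho_0(x):=\operatorname{tr}(D_t|_{T_x\Sigma_4})/|D_tx|^2$. The Gauss equation gives $\Ric(\partial_{x_4},\partial_{x_4})=t^{-2}\rho_0$ along $\Sigma_4$, so the Jacobi operator of $\Sigma_4\subset E_t$ is
\begin{equation}\label{eq:jacobi}
\Delta_{\Sigma_4}+t^{-2}\rho_0.
\end{equation}

Split $X=X'\oplus X''$ into the first three components and the last one. Thus $X''$ consists of the $\G$-invariant functions $f$ with $f\circ\sigma_1=(-1)^mf$. Let $n(t)$ be the number of eigenvalues $\lambda<t^{-2}$ of \eqref{eq:eigen} on $X''$, at a trivial solution.

\begin{proposition}\label{prop:trivindex}
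There is a sign $\varepsilon=\pm1$ such that $i(t,\{v\})=\varepsilon\,(-1)^{n(t)}$ for all $v\in\TT$ and all $t$ with $t^{-2}\notin\{\Lambda_j:j\geq0\}$.
\end{proposition}

\begin{proof}
For $\sigma$ as in Lemma~\ref{lem:trivial}, the map $u\mapsto u\circ\sigma$ is a linear automorphism of $X$ that commutes with $K(t,\cdot)$. So it suffices to consider one $v\in\TT$. Since $K(t,\cdot)$ also commutes with $u\mapsto\tau_4\circ u$, its derivative at $v$ splits as $A\oplus T_t$. Here $A\colon X'\to X'$ is independent of $t$, and
\begin{equation*}
T_tf=(1-\Delta)^{-1}\big((1+t^{-2}\rho)f\big),\qquad f\in X''.
\end{equation*}
The operator $T_t$ is compact and self-adjoint for the $W^{1,2}$ inner product, and
\begin{equation*}
\langle f-T_tf,f\rangle_{W^{1,2}}=\int_{S^2}|\nabla f|^2-t^{-2}\rho f^2.
\end{equation*}
Thus $1$ is not an eigenvalue of $T_t$, and exactly $n(t)$ of its eigenvalues exceed $1$. By (D3), it remains to show that $1$ is not an eigenvalue of $A$.

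Suppose $A\xi=\xi$. Then $\xi$ is a smooth solution of the linearization of \eqref{eq:main} at $v$. Linearizing \eqref{eq:constraint}, we see that $\dot q:=2\langle D_tv,\xi\rangle$ satisfies $\Delta\dot q=2\dot q$, and hence vanishes. So $\xi$ is tangent to $\Sigma_4$, and $\xi=\dd v(Y)$ for a vector field $Y$ on $S^2$ that is invariant under $\sigma_1,\sigma_2,\sigma_3$.

Let $\phi_s$ be the flow of $Y$. The tension field of $v\circ\phi_s$ is $O(s^2)$, so the Dirichlet energy of $v\circ\phi_s$ has zero second derivative at $s=0$. This energy equals $|\Sigma_4|+\frac12\int_{S^2}(\alpha_s-\beta_s)^2$, where $\alpha_s,\beta_s$ are the singular values of $\dd(v\circ\phi_s)$. Therefore $\alpha_s-\beta_s$ vanishes to first order in $s$, which means that $Y$ is a conformal vector field. By invariance, $Y$ vanishes at the six points $\pm e_i$. A nonzero conformal vector field on $S^2$ has at most two zeros, so $\xi=0$.
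\end{proof}

\section{Eigenvalue problems of Sturm--Liouville type}\label{sec:sturm}

\subsection{Nodal sets}
For a smooth $\G$-invariant function $V$ on $S^2$, let
\begin{equation*}
Q_V(\psi):=\int_{S^2}|\nabla\psi|^2-V\psi^2,
\end{equation*}
and let $\ind_\G(V)$ be the number of negative eigenvalues of $-\Delta-V$ on $\G$-invariant functions. Denote by $H_i$ the open hemisphere $\{y_i>0\}$.

\begin{definition}
If $\G=\G_0$, we call $V$ \emph{admissible} if $Q_V\geq0$ on $W_0^{1,2}(H_2)$ and on $W_0^{1,2}(H_3)$. If $\G=\OO(2)$, we call every $\G$-invariant $V$ admissible.
\end{definition}

\begin{lemma}\label{lem:nodal}
Let $V$ be admissible, and let $f\not\equiv0$ be a $\G$-invariant solution of $\Delta f+Vf=0$. Then:
\begin{enumerate}[\rm (i)]
\item every nodal domain of $f$ is $\G$-invariant;
\item $0$ is a regular value of $f$;
\item if $f^{-1}(0)$ consists of $k$ circles, then $(-1)^kf(e_1)f(-e_1)>0$;
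\item every $\G$-invariant solution is a multiple of $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that each nodal domain $\Omega$ is $\G$-invariant and meets both circles $\partial H_2$ and $\partial H_3$. If $\G=\OO(2)$, this holds because the orbits are connected. Let $\G=\G_0$, and suppose that $\Omega$ misses $\partial H_i$ for some $i\in\{2,3\}$. After a reflection, $\Omega\subset H_i$. The function $\psi:=|f|\mathbf 1_\Omega$ lies in $W_0^{1,2}(H_i)$ and has $Q_V(\psi)=0$, so it minimizes $Q_V$ on this space. It is thus a nonnegative solution of $\Delta\psi+V\psi=0$ in $H_i$, and the strong maximum principle gives $\Omega=H_i$. By Hopf's lemma, the normal derivative of $f$ along $\partial H_i$ is nonzero. This is impossible, since $f$ is even in $y_i$. So $\Omega$ meets both circles. It then meets its images under $\sigma_2$ and $\sigma_3$, and hence equals them. This proves the claim and (i).

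Next, choose a path in the connected open set $\Omega\setminus\{\pm e_1\}$ from $\partial H_2$ to $\partial H_3$. Fold it into the lune $\{y_2\geq0,\,y_3\geq0\}$ by the map $y\mapsto(y_1,|y_2|,|y_3|)$. The folded path still lies in $\Omega\setminus\{\pm e_1\}$. It contains a simple arc that joins the two sides of the lune and otherwise stays in its interior. The four images of this arc under $\G_0$ form a Jordan curve $\gamma_\Omega\subset\Omega$ that separates $e_1$ from $-e_1$.

The curves $\gamma_\Omega$ are pairwise disjoint, so they are linearly ordered from $e_1$ to $-e_1$. If $\gamma_{\Omega'}$ lies between $\gamma_\Omega$ and $\gamma_{\Omega''}$, then it separates $\overline\Omega$ from $\overline{\Omega''}$. In particular, no point lies in the closure of three nodal domains.

Suppose that $f(y)=0$ and $\dd f(y)=0$. By \cite[Theorem~2.5]{Che76}, the nodal set divides a neighborhood of $y$ into at least four sectors, on which the sign of $f$ alternates. By the previous paragraph, all positive sectors lie in a single nodal domain $\Omega^+$, and all negative sectors lie in a single nodal domain $\Omega^-$. Joining two positive sectors within $\Omega^+$, we obtain a Jordan curve in $\Omega^+\cup\{y\}$ that separates two negative sectors. This contradicts the connectedness of $\Omega^-$, and proves (ii).

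Invariance under $\G_0$ forces $\dd f(\pm e_1)=0$, so $f(\pm e_1)\neq0$ by (ii). This applies to every nonzero invariant solution, so evaluation at $e_1$ is injective on the space of invariant solutions. This gives (iv).

Finally, $k$ disjoint circles divide $S^2$ into $k+1$ nodal domains. List them as $\Omega_0,\dots,\Omega_k$, in the order of their curves. Then $e_1\in\Omega_0$ and $-e_1\in\Omega_k$. Only consecutive domains can share a boundary circle, and they must do so because $S^2$ is connected. Their signs alternate by (ii), which gives (iii).
\end{proof}

To identify $k$, we deform the operator while keeping $f$ in its kernel. A related deformation, by a potential supported on the nodal set, was used by Berkolaiko, Cox and Marzuola \cite{BCM19}.

\begin{proposition}\label{prop:count}
In Lemma~\ref{lem:nodal}, the number $k$ of nodal circles equals $\ind_\G(V)$.
\end{proposition}

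\begin{proof}
Let $j:=\ind_\G(V)$. The form $Q_V$ vanishes on the $(k+1)$-dimensional space spanned by the invariant functions $f\mathbf 1_\Omega$, where $\Omega$ runs over the nodal domains. The invariant kernel of $\Delta+V$ has dimension one, so $k+1\leq j+1$.

For the reverse inequality, let $s\geq0$ and consider
\begin{equation*}
Q^s(\psi):=Q_V(\psi)+s\int_{S^2}|f\nabla\psi-\psi\nabla f|^2.
\end{equation*}
Setting $h_s:=(1+sf^2)^{1/2}$ and integrating by parts, we find $Q^s(\psi)=Q_{V_s}(h_s\psi)$, where
\begin{equation*}
V_s:=\frac{V-s|\nabla f|^2-s\operatorname{div}(f\nabla f)}{h_s^2}-\frac{\Delta h_s}{h_s}.
\end{equation*}
Each $V_s$ is admissible, because $Q^s\geq Q_V$. Moreover, $f$ lies in the null space of the bilinear form of $Q^s$, so $h_sf$ lies in the kernel of $\Delta+V_s$. By Lemma~\ref{lem:nodal}(iv), the invariant kernel of $\Delta+V_s$ has dimension exactly one for every $s\geq0$. Since eigenvalues depend continuously on $s$, it follows that $\ind_\G(V_s)=j$ for all $s\geq0$.

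Thus $Q^s\leq0$ on some $(j+1)$-dimensional space. Each element $\psi$ of an $L^2$-orthonormal basis of this space satisfies
\begin{equation*}
\int_{S^2}|\nabla\psi|^2+s\int_{S^2}|f\nabla\psi-\psi\nabla f|^2\leq\max|V|.
\end{equation*}
Letting $s\to\infty$ and using Rellich's theorem, we obtain $L^2$-orthonormal functions $\psi_0,\dots,\psi_j\in W^{1,2}(S^2)$ with $f\nabla\psi_l=\psi_l\nabla f$. Each $\psi_l/f$ is constant on each nodal domain of $f$. Hence $j+1\leq k+1$.
\end{proof}

We now return to minimal spheres. The following hypothesis on $t$ will be used:
\begin{equation}\label{eq:range}
t\geq\max\{b,c\}\qquad\text{or}\qquad\G=\OO(2).
\end{equation}

\begin{corollary}\label{cor:sturm}
Let $(t,u)\in\ZZ$, and assume \eqref{eq:range}. If $\lambda_j(t,u)\leq t^{-2}$, then this eigenvalue is simple among $\G$-invariant functions. Its eigenfunction $f$ has $0$ as a regular value, has exactly $j$ nodal circles, and satisfies $f\circ\sigma_1=(-1)^jf$.

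If $\G=\G_0$, then every solution of \eqref{eq:eigen} with $\lambda<t^{-2}$ is $\G$-invariant.
\end{corollary}

\begin{proof}
Suppose $\G=\G_0$, and let $i\in\{2,3\}$. We have $u_i(y)=0$ if and only if $u(\sigma_iy)=u(y)$. Since $u$ is injective, this happens if and only if $y_i=0$. So $u_i$ vanishes on $\partial H_i$ and has one sign in $H_i$. By \eqref{eq:main}, it is a first Dirichlet eigenfunction of $H_i$ for the weight $\rho$, with eigenvalue $b^{-2}$ or $c^{-2}$. Consequently,
\begin{equation}\label{eq:dirichlet}
\int_{H_i}|\nabla\psi|^2\geq t^{-2}\int_{H_i}\rho\,\psi^2\qquad\text{for all }\psi\in W_0^{1,2}(H_i).
\end{equation}
Thus no eigenfunction with $\lambda<t^{-2}$ is odd under $\sigma_2$ or $\sigma_3$, which proves the last assertion.

For either choice of $\G$, the potential $V=\lambda_j\rho$ is admissible; for $\G_0$ this is \eqref{eq:dirichlet}. By Lemma~\ref{lem:nodal}, $\lambda_j$ is simple and $0$ is a regular value of $f$. Then $\ind_\G(V)=j$, so $f$ has $j$ nodal circles by Proposition~\ref{prop:count}. As $\rho$ is invariant under $\sigma_1$, simplicity gives $f\circ\sigma_1=\pm f$. The sign is determined by Lemma~\ref{lem:nodal}(iii).
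\end{proof}

\subsection{Growth estimates}
The following bound for the eigenvalues of the planar solution is uniform in $b$ and $c$.

\begin{proposition}\label{prop:growth}
For all $a,b,c>0$ and $m\geq2$, we have $\Lambda_m<m^2/a^2$.
\end{proposition}

\begin{proof}
Our test functions on $\Sigma_4$ are the polynomials $P(z)$ of degree at most $m$ in $z:=x_1/a$. They are $\G$-invariant and form a space of dimension $m+1$. Parametrize $\Sigma_4$ by $\big(az,\,b\sqrt{1-z^2}\cos\theta,\,c\sqrt{1-z^2}\sin\theta,\,0\big)$, and put
\begin{equation*}
\beta=\beta(\theta):=a^2\big(b^{-2}\cos^2\theta+c^{-2}\sin^2\theta\big),\qquad B:=z^2+\beta(1-z^2).
\end{equation*}
Then $\dd A=bc\sqrt B\,\dd z\,\dd\theta$ and $|\nabla z|^2=\beta(1-z^2)/(a^2B)$. Hence
\begin{equation}\label{eq:rayleigh}
\int_{\Sigma_4}|\nabla P(z)|^2\,\dd A=\int_{-1}^1p\,(P')^2\,\dd z,\qquad
\int_{\Sigma_4}\rho_0P(z)^2\,\dd A=\int_{-1}^1w\,P^2\,\dd z,
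\end{equation}
where $w(z):=bc\int_0^{2\pi}\rho_0\sqrt B\,\dd\theta$ and
\begin{equation*}
p(z):=\frac{bc}{a^2}\int_0^{2\pi}\beta\,\frac{1-z^2}{\sqrt B}\,\dd\theta.
\end{equation*}
Testing the equation $-\Delta_{\Sigma_4}z=a^{-2}\rho_0z$ against functions of $z$ gives
\begin{equation}\label{eq:wp}
z\,w(z)=-a^2p'(z).
\end{equation}

The key point is that $p$ is a positive superposition of the functions $\sqrt{\ell^2-z^2}$. For $|z|<1$, the substitution $1-\ell^2=(1-z^2)\sin^2\phi$ yields
\begin{align*}
\int_{|z|}^1\frac{\ell\,\sqrt{\ell^2-z^2}\;\dd\ell}{\sqrt{1-\ell^2}\,\big(\ell^2+\beta(1-\ell^2)\big)^2}
&=(1-z^2)\int_0^{\pi/2}\frac{\cos^2\phi\;\dd\phi}{(\cos^2\phi+B\sin^2\phi)^2}\\
&=\frac\pi4\,\frac{1-z^2}{\sqrt B}.
\end{align*}
Together with \eqref{eq:wp}, this shows that, for $0<|z|<1$,
\begin{equation*}
p(z)=\int_{|z|}^1\sqrt{\ell^2-z^2}\;\kappa(\ell)\,\dd\ell,\qquad
w(z)=a^2\int_{|z|}^1\frac{\kappa(\ell)}{\sqrt{\ell^2-z^2}}\,\dd\ell,
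\end{equation*}
where $\kappa$ is the positive, continuous and integrable function on $(0,1)$ given by
\begin{equation*}
\kappa(\ell):=\frac{4bc}{\pi a^2}\,\frac{\ell}{\sqrt{1-\ell^2}}\int_0^{2\pi}\frac{\beta\;\dd\theta}{\big(\ell^2+\beta(1-\ell^2)\big)^2}.
\end{equation*}
Set $P_\ell(\phi):=P(\ell\cos\phi)$. By Fubini's theorem and the substitution $z=\ell\cos\phi$,
\begin{equation}\label{eq:superpose}
\int_{-1}^1\Big(p\,(P')^2-\frac{m^2}{a^2}\,wP^2\Big)\dd z=\int_0^1\kappa(\ell)\int_0^\pi\big((P_\ell')^2-m^2P_\ell^2\big)\,\dd\phi\,\dd\ell.
\end{equation}

Each $P_\ell$ is a linear combination of $1,\cos\phi,\dots,\cos m\phi$. So the inner integral on the right is nonpositive, and it vanishes only if $P_\ell$ is a multiple of $\cos m\phi$. If $P\neq0$, the latter forces the largest root of $P$ to be $\ell\cos\frac{\pi}{2m}$. Since $m\geq2$, this holds for at most one $\ell$. Thus \eqref{eq:superpose} is negative for all $P\neq0$. The conclusion follows from \eqref{eq:rayleigh} and the min-max principle.
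\end{proof}

\begin{corollary}\label{cor:instants}
The bifurcation instants $a_m$ of $\Sigma_4\subset E(a,b,b,d)$ defined in \cite{BP} satisfy $a_m<md$ for all $m\geq2$.
\end{corollary}

\begin{proof}
At $a=a_m$, the sphere $\Sigma_4$ has a rotationally invariant Jacobi field with exactly $m$ nodal circles, see \cite[Sec.~5]{BP}. By \eqref{eq:jacobi} and Corollary~\ref{cor:sturm} with $\G=\OO(2)$, this means that $\Lambda_m=d^{-2}$. Proposition~\ref{prop:growth} gives $d^{-2}<m^2/a_m^2$.
\end{proof}

\section{Arbitrarily many nonplanar minimal $2$-spheres}\label{sec:main}

In this section we prove Theorem~\ref{thmA}. Consider the set
\begin{equation*}
\ZZ^m:=\big\{(t,u)\in\ZZ:\ t\text{ satisfies \eqref{eq:range}},\ u_4\not\equiv0,\ \lambda_m(t,u)=t^{-2}\big\}.
\end{equation*}
Recall that $u_4$ solves \eqref{eq:eigen} with $\lambda=t^{-2}$. By Corollary~\ref{cor:sturm}, if $t$ satisfies \eqref{eq:range}, then
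\begin{equation}\label{eq:Zm}
\ZZ^m(t)=\big\{u\in\ZZ(t):u(S^2)\text{ meets }\Sigma_4\text{ transversely in exactly $m$ circles}\big\}.
\end{equation}
A planar $2$-sphere in $E_t$ is a whole hyperplane section, so its intersection with $\Sigma_4$ has at most one component. As $m\geq2$, the spheres in \eqref{eq:Zm} are nonplanar.

\begin{theorem}\label{thm:degree}
Suppose that $t=d$ satisfies \eqref{eq:range} and that $a\geq md$. Then $\ZZ^m(d)$ is compact and relatively open in $\ZZ(d)$, and
\begin{equation*}
i\big(d,\ZZ^m(d)\big)=\pm2\,\#\TT\neq0.
\end{equation*}
\end{theorem}

\begin{proof}
Every $t$ in $I:=[d,a]$ satisfies \eqref{eq:range}. By Proposition~\ref{prop:growth}, $\Lambda_m<d^{-2}$. We apply Corollary~\ref{cor:sturm} to $(d,v)$ with $v\in\TT$. It shows that $\Lambda_1,\dots,\Lambda_m$ are simple. It also shows that $\Lambda_1=a^{-2}$, because the eigenfunction $v_1$ has one nodal circle. Therefore
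\begin{equation*}
t_*:=\Lambda_m^{-1/2}\in(d,a).
\end{equation*}
Consider the following subsets of the compact set $\ZZ_I$:
\begin{align*}
\mathcal C&:=\{(t,u)\in\ZZ_I:\lambda_m(t,u)=t^{-2}\},\\
\mathcal O&:=\{(t,u)\in\ZZ_I:\lambda_{m-1}(t,u)<t^{-2}<\lambda_{m+1}(t,u)\}.
\end{align*}
The first is compact, the second is open in $\ZZ_I$, and $\mathcal C\subset\mathcal O$ by Corollary~\ref{cor:sturm}. If $(t,u)\in\mathcal O$ and $u_4\not\equiv0$, then $t^{-2}$ is an eigenvalue, which can only be $\lambda_m(t,u)$. Thus
\begin{equation}\label{eq:sets}
\ZZ^m_I=\mathcal O\setminus(I\times\TT),\qquad \mathcal C=\ZZ^m_I\cup(\{t_*\}\times\TT).
\end{equation}
So $\ZZ^m_I$ is open in $\ZZ_I$, and $\ZZ^m_J$ is compact for every compact interval $J\subset I\setminus\{t_*\}$. By (D2), the integer
\begin{equation*}
\mu(t):=i\big(t,\ZZ^m(t)\big)
\end{equation*}
is constant on each of $[d,t_*)$ and $(t_*,a]$.

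We claim that $\ZZ^m(a)$ is empty. If $u\in\ZZ^m(a)$, then $u_1$ and $u_4$ both lie in the invariant eigenspace of $\lambda_m(a,u)=a^{-2}$. This eigenspace has dimension one, so $u(S^2)$ is planar, a contradiction. Hence $\mu=0$ on $(t_*,a]$.

Now choose $J=[t_-,t_+]\subset I$ with $t_-<t_*<t_+$, so small that $\Lambda_{m-1}<t^{-2}<\Lambda_{m+1}$ on $J$. By \eqref{eq:sets}, the set $\mathcal O_J=\mathcal C_J\cup(J\times\TT)$ is compact and open in $\ZZ_J$. By (D1), (D2) and Proposition~\ref{prop:trivindex},
\begin{equation*}
\mu(t_-)+\varepsilon\,(-1)^{n(t_-)}\,\#\TT=\mu(t_+)+\varepsilon\,(-1)^{n(t_+)}\,\#\TT.
\end{equation*}
The eigenfunction of $\Lambda_m$ has parity $(-1)^m$ under $\sigma_1$, so it lies in $X''$. Hence $n(t_-)=n(t_+)+1$, and $\mu(d)=\mu(t_-)=\pm2\,\#\TT$.
\end{proof}

\begin{lemma}\label{lem:area}
Let $\G=\G_0$ and $(t,u)\in\ZZ^m$. Then the Laplacian of the metric $\rho\,g_{S^2}$ has exactly $m$ eigenvalues less than $t^{-2}$, and $|u(S^2)|\leq4\pi mt^2$.
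\end{lemma}

\begin{proof}
By Corollary~\ref{cor:sturm}, the eigenvalues less than $t^{-2}$ in the full spectrum are $\lambda_0,\dots,\lambda_{m-1}$. So the $m$-th eigenvalue of the full spectrum is $t^{-2}$. By conformality and \eqref{eq:main},
\begin{equation*}
2\,|u(S^2)|=\int_{S^2}|\dd u|^2=\int_{S^2}\rho\,\langle D_tu,u\rangle=\int_{S^2}\rho.
\end{equation*}
The right-hand side is the area of $\rho\,g_{S^2}$, which is at most $8\pi mt^2$ by Theorem~\ref{thm:knpp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $\G=\G_0$ if (I) holds. Otherwise, $b=c>d$, and we take $\G=\OO(2)$. For $2\leq m\leq a/d$, Theorem~\ref{thm:degree} and (D1) provide some $u\in\ZZ^m(d)$. Let $S_m:=u(S^2)$. By Lemma~\ref{lem:fixed}, \eqref{eq:equiv} and \eqref{eq:Zm}, this is a nonplanar embedded minimal $2$-sphere with the stated symmetries and intersection with $\Sigma_4$. The area bound in case (I) is given by Lemma~\ref{lem:area}.

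It remains to show that $m$ is determined by the congruence class of $S_m$. Recall that isometries of $E_d$ are orthogonal maps that commute with $D_d$. The metric $\rho\,g_{S^2}$ corresponds under $u$ to the induced metric of $S_m$ multiplied by $\operatorname{tr}(D_d|_{T_xS_m})/|D_dx|^2$. So its spectrum is a congruence invariant, and in case (I) it determines $m$ by Lemma~\ref{lem:area}. In the remaining case, $d$ is strictly smaller than the other three semiaxes. Every isometry then preserves $\Sigma_4$, and hence the number of components of $S_m\cap\Sigma_4$.
\end{proof}

\section{Asymptotic behavior as $a\to\infty$}\label{sec:asymptotic}

In this section we prove Theorem~\ref{thmB}. We fix $b,c$ and $m$, take $\G=\G_0$, and let $a$ vary. We write $\Sigma_1(t)$ for the sphere $\Sigma_1\subset E(a,b,c,t)$.

\begin{proposition}\label{prop:limit}
Let $a_n\to\infty$ and $t_n\to t\in(0,\infty)$. Let $u^n\in\UU$ parametrize minimal spheres $S_n\subset E(a_n,b,c,t_n)$ of uniformly bounded area. After passing to a subsequence, there is an integer $k\geq1$ such that:
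\begin{enumerate}[\rm (i)]
\item $S_n$ converges to $\Sigma_1(t)$ with multiplicity $k$, smoothly away from the points $p_\pm:=(0,0,0,\pm t)$, and $|S_n|\to k\,|\Sigma_1(t)|$;
\item $S_n$ meets $\Sigma_4$ transversely in exactly $k$ circles;
\item $S_n$ has Morse index at least $k-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\Sigma:=\Sigma_1(t)$. We identify the part $\{|x_1|<a_n\}$ of $E(a_n,b,c,t_n)$ with $(-a_n,a_n)\times\Sigma$ by means of
\begin{equation*}
(x_1,x_2,x_3,x_4)\longmapsto\big(x_1,\,r x_2,\,r x_3,\,r\,\tfrac{t_n}{t}\,x_4\big),\qquad r:=\sqrt{1-x_1^2/a_n^2}.
\end{equation*}
This map commutes with every $\tau_i$. The induced metrics converge smoothly on compact sets to the product metric of $\R\times\Sigma$.

Each $S_n$ is connected and invariant under $\tau_1\tau_4^m$, so it meets $\{x_1=0\}$. By the monotonicity formula, there is $\delta>0$ with the following property: for each $R$, once $n$ is large, $S_n$ has area at least $\delta$ in every slab $\{l<x_1<l+1\}$ with $|l|\leq R$ that it crosses. The area bound thus keeps $S_n$ in a fixed compact subset of $\R\times\Sigma$.

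By Theorem~\ref{thm:white}, a subsequence converges to a closed connected minimal surface that meets $\{x_1=0\}$. The function $x_1$ is harmonic on this surface, so the limit is $\Sigma$. Let $k$ be its multiplicity; then $|S_n|\to k|\Sigma|$. The convergence is smooth away from a finite set $F\subset\Sigma$, which we enlarge to be $\G_0$-invariant and to contain $p_\pm$.

Choose geodesic disks $B_p\subset\Sigma$ centered at the points $p\in F$, of equal small radius and with disjoint closures. We take them so small that the closures of $B_{p_\pm}$ miss $\{x_4=0\}$. For large $n$, the part of $S_n$ over $\Sigma\setminus\bigcup_pB_p$ consists of $k$ disjoint graphs, which we call \emph{sheets}. They are ordered by the height $x_1$, which $\G_0$ preserves, so each sheet is $\G_0$-invariant. We call the components of the part of $S_n$ over $\overline{B_p}$ the \emph{pieces} over $p$. Form the graph whose vertices are the sheets and the pieces, and whose edges are their common boundary circles. Since $S_n$ is a sphere, this graph is a tree.

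Let $p\in F\setminus\{p_\pm\}$, and choose $g\in\G_0$ with $gp\neq p$. If a piece $C$ over $p$ had two boundary circles, they would lie on different sheets. The piece $gC\neq C$ would be attached to the same two sheets, giving a cycle in the tree. So each piece over $p$ has exactly one boundary circle, and therefore converges to $B_p$ with multiplicity one. By Theorem~\ref{thm:white}, this convergence is smooth. This proves (i), and we may now take $F=\{p_\pm\}$.

For large $n$, each sheet meets $\{x_4=0\}$ transversely in one circle, and the pieces miss $\{x_4=0\}$. This proves (ii).

The boundary circles of a piece $C$ are now invariant under $\tau_2\tau_3$. Hence so is $C$, and so is each of the disjoint closed disks that form the closure of $S_n\setminus C$. By Brouwer's theorem, each of these disks contains a fixed point of $\tau_2\tau_3$. The only such points on $S_n$ are $u^n(\pm e_1)$. So each piece has one or two boundary circles. The tree has $2k$ edges and $k$ sheets, hence $k+1$ pieces, and exactly $k-1$ of the pieces have two boundary circles.

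These $k-1$ pieces are unstable for large $n$. Otherwise, Schoen's curvature estimate for stable minimal surfaces \cite{Sch83} would give a sequence of them converging smoothly, with multiplicity two, to one of the disks $\overline{B_{p_\pm}}$. They would then be connected double covers of a disk, which is impossible. Since the pieces are disjoint, (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $d^*:=\max\{b,c,d\}$ and $J:=[d,d^*]$. On $\ZZ_J$, consider the continuous function
\begin{equation*}
\Theta(t,u):=\frac{|u(S^2)|}{|\Sigma_1(t)|}.
\end{equation*}
Fix a constant $\Theta_0$ larger than both $m+1$ and $4\pi m(d^*)^2/|\Sigma_1(d^*)|$. Arguing by contradiction with Proposition~\ref{prop:limit}, we find $a_0\geq md^*$ such that the following holds for all $a\geq a_0$. If $(t,u)\in\ZZ_J$ and $\Theta(t,u)\leq\Theta_0$, then there is an integer $k$ with $|\Theta(t,u)-k|\leq\frac14$ such that $u(S^2)$ meets $\Sigma_4$ transversely in exactly $k$ circles and has index at least $k-1$.

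For $a\geq a_0$, the set
\begin{equation*}
\mathcal W:=\big\{(t,u)\in\ZZ_J:|\Theta(t,u)-m|<\tfrac12\big\}=\big\{(t,u)\in\ZZ_J:|\Theta(t,u)-m|\leq\tfrac14\big\}
\end{equation*}
is therefore open in $\ZZ_J$, and it is compact by Proposition~\ref{prop:compact}. We have $\mathcal W(d^*)\subset\ZZ^m(d^*)$ by \eqref{eq:Zm}. Conversely, elements of $\ZZ^m(d^*)$ satisfy $\Theta\leq\Theta_0$ by Lemma~\ref{lem:area}, so they lie in $\mathcal W(d^*)$. By (D2) and Theorem~\ref{thm:degree},
\begin{equation*}
i\big(d,\mathcal W(d)\big)=i\big(d^*,\ZZ^m(d^*)\big)\neq0.
\end{equation*}
Choose $u\in\mathcal W(d)$ and set $S_m(a):=u(S^2)$. This sphere meets $\Sigma_4$ transversely in exactly $m\geq2$ circles, so it is nonplanar, and its index is at least $m-1$. Every sequence $a_n\to\infty$ has a subsequence to which Proposition~\ref{prop:limit} applies, necessarily with $k=m$. This gives the stated convergence.

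Finally, the maximum of the norm of the second fundamental form of $S_m(a)$ tends to infinity with $a$. Otherwise, some of these spheres would be connected $m$-fold covers of $\Sigma_1$. By the smooth convergence elsewhere, the points where this maximum is attained approach $\{(0,0,0,\pm d)\}$. For the other two spheres in the statement, they approach $\{(0,\pm b,0,0)\}$ and $\{(0,0,\pm c,0)\}$, respectively. When the four semiaxes are distinct, every isometry of $E(a,b,c,d)$ preserves each coordinate axis. So the three spheres are pairwise noncongruent for large $a$.
\end{proof}

\end{document}
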